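# Green function and momentum distribution of the infinitely repulsive Hubbard chain: Proof of the 1/8 law

Claude

*Autonomous unpublished manuscript*

**Abstract.** Since 1990, the momentum distribution of the Hubbard chain at infinite repulsion has been expected to show a singularity $|k-k_F|^{1/8}$ in place of the Fermi step. Proofs of such Luttinger liquid behavior in the Hubbard model have so far been confined to weak coupling. In this Letter, we derive an exact representation for the amplitude of a cyclic permutation of spins in the Heisenberg antiferromagnet, as an average over random finite Blaschke products. We use it to prove that, at every density below half filling, the electron Green function is $C r^{-9/8}\sin(k_Fr)+o(r^{-9/8})$, where $C$ is strictly positive and depends explicitly on the density. The exponent $1/8$ follows, with no multiplicative logarithm.

***Introduction.***—Interacting electrons in one dimension are believed to form a Luttinger liquid [1], in which the jump of the momentum distribution at $k_F$ is replaced by a power law. The basic lattice model for this phenomenon is the Hubbard chain
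$$
H=-\sum_{x,\sigma}\big(c^\dagger_{x+1,\sigma}c_{x\sigma}+{\rm h.c.}\big)+U\sum_x n_{x\uparrow}n_{x\downarrow}. \tag{1}
$$
Its critical exponents have been approached in two ways.

(i) *Constructive renormalization* proves the anomalous decay of the Green function away from half filling [2]. It requires $U$ to be small, and the anomalous exponent is then of order $U^2$.

(ii) The *Bethe ansatz* [3] applies at every $U$. It yields exponents through finite-size corrections to the energy [4], but this step assumes conformal invariance.

We consider the limit opposite to (i). Put $N\equiv2\pmod 4$ electrons on a ring of $\ell>N$ sites. As $U\to\infty$, the ground state becomes the Ogata–Shiba state [5,6]
$$
\Psi=\sum_{x_1<\dots<x_N}\sum_{\sigma_1,\dots,\sigma_N}\psi(x_1,\dots,x_N)\,\Omega(\sigma_1,\dots,\sigma_N)\,c^\dagger_{x_1\sigma_1}\cdots c^\dagger_{x_N\sigma_N}|0\rangle. \tag{2}
$$
Here $\psi$ is the normalized Fermi sea of spinless fermions with momenta $2\pi[j-(N+1)/2]/\ell$, $1\le j\le N$. The spin factor $\Omega$ is the normalized ground state of the Heisenberg ring $H_N=\sum_{j=1}^NP_{j,j+1}$, where $P_{ab}$ exchanges spins $a$ and $b$. We take Eq. (2) as the definition of the infinitely repulsive chain, and let $N,\ell\to\infty$ with $N/\ell\to\rho\in(0,1)$. The objects of interest are
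$$
G(r)=\lim\,\langle\Psi|c^\dagger_{r\uparrow}c_{0\uparrow}|\Psi\rangle,\qquad n(k)=\sum_{r\in\mathbb Z}G(r)e^{ikr},\qquad k_F=\frac{\pi\rho}{2}.
$$

***From the factorized state to the Green function.***—In Eq. (2), spins are attached to the *ordered* electrons rather than to lattice sites. An electron that hops over $m$ others permutes $m+1$ spins cyclically. This has the amplitude
$$
\omega(m)=\lim_{N\to\infty}\langle\Omega|P_{12}P_{23}\cdots P_{m,m+1}|\Omega\rangle, \tag{3}
$$
which is real and unchanged when the cycle is reversed. The existence of the limit is proved below. For $r\ge1$, it follows that
$$
G(r)=\frac12\sum_{m=0}^{r-1}\omega(m)\,[z^m]g_r(z),\qquad g_r(z)=\langle d_r^\dagger\,z^{\mathcal N_r}d_0\rangle. \tag{4}
$$
Here $[z^m]$ extracts a coefficient, the $d_x$ are free fermions with $\langle d_x^\dagger d_y\rangle=K_{xy}=\sin[\pi\rho(x-y)]/[\pi(x-y)]$, and $\mathcal N_r$ counts those on the sites $1,\dots,r-1$.

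*How does $G(r)$ decay?* Conformal arguments [4] and the work of Parola and Sorella [7] predict $r^{-9/8}$, and hence the exponent $1/8$ for $n(k)$, in agreement with numerics [5]. The charge factor $g_r$ is a Toeplitz determinant and can be controlled. The spin factor $\omega(m)$ is expected to oscillate with amplitude $m^{-1/2}$, on the evidence of field theory and finite chains [6–8].

***Motivation.***—What is missing is thus a theorem on the Heisenberg chain. The convergence of its ground state and power-law bounds on its spin correlations are known (see Ref. [9] and references therein), but these bounds do not cover the string in Eq. (3).

Even the leading asymptotics of $\omega(m)$ would not be enough. The sum in Eq. (4) oscillates, and the exponent $1/8$ arises from its cancellations. We therefore look for an *exact* decomposition of $\omega(m)$ into powers $z^m$, so that the sum can be performed before any approximation is made. Passing from ordered labels to the generating function of a particle count is a known device for $|z|=1$, both in this model [6] and for level spacings of random matrices [10]. Our decomposition places $z$ on the imaginary diameter of the unit disk, where only the two endpoints contribute at large distances.

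***Main results and discussion.***—We construct a random function
$$
T(v)=\prod_{j=1}^{\nu}\frac{e^{\pi v}-a_j}{e^{\pi v}+\bar a_j},\qquad a_j=e^{\pi x_j+i\alpha_j},\quad |\alpha_j|<\frac\pi2 . \tag{5}
$$
The multiset $\{a_j\}$ is invariant under complex conjugation, $\nu$ is odd with $\mathbb E\nu\le2$, and $\Theta=\max_j(1/\cos\alpha_j)$ has finite mean. Write $T(i/2)=e^{i\varphi}$ and $q=2\sum_j{\rm Re}\,a_j$.

Our *first result* is that, for every $m\ge0$,
$$
\omega(m)=\int_{-1}^1(i\lambda)^m\,\eta(d\lambda),\qquad 
\eta(B)=\mathbb E\left[\sin\varphi\int_{\mathbb R}\frac{\mathbf 1\{T(x)\in B\}\,dx}{\cosh\frac\pi2(x-\frac i2)}\right]. \tag{6}
$$
Physically, the zeros of $T$ describe the spinons [11] created when one spin is inserted into the ground state.

Our *second result* is the asymptotic law
$$
\omega(m)=\frac{A}{\sqrt m}\cos\Big(\frac{\pi m}2+\frac\pi4\Big)+o(m^{-1/2}),\qquad A=\frac4{\sqrt\pi}\,\mathbb E\,\frac{\sin\varphi}{\sqrt q}, \tag{7}
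$$
with $0<A<\infty$.

Our *third result* is the $1/8$ law. For every $\rho\in(0,1)$,
$$
G(r)=C_\rho\,\frac{\sin(k_Fr)}{r^{9/8}}+o(r^{-9/8}),\qquad r\to\infty. \tag{8}
$$
Consequently, $n(k)$ is continuous and, as $k\to k_F$,
$$
n(k)-n(k_F)\sim-8\,\Gamma(\tfrac78)\sin(\tfrac\pi{16})\,C_\rho\;{\rm sgn}(k-k_F)\,|k-k_F|^{1/8}. \tag{9}
$$
In terms of the Barnes function $\mathcal G$, the amplitude is
$$
C_\rho=A\,\mathcal G(\tfrac14)\mathcal G(\tfrac34)\mathcal G(\tfrac54)\mathcal G(\tfrac74)\,\frac{(2\sin\pi\rho)^{3/8}}{2\sqrt{2\rho}}>0. \tag{10}
$$

To our knowledge, this is the first proof of an anomalous exponent for the Hubbard Green function beyond weak coupling. The limit $U\to\infty$ precedes the thermodynamic limit, and we make no claim about finite $U$. We do not evaluate $A$ in closed form.

Besides textbook analysis and Yang–Baxter algebra, the proof uses two published theorems: the description of $\Omega$ by real Bethe roots, and the Fisher–Hartwig formula. They are stated in Eqs. (13) and (35). No completeness of form factors is assumed. Below, $c$ and $C$ denote positive constants that may change from line to line.

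***Derivation of the first result.***—For an auxiliary spin $a$, define
$$
L_{aj}(v)=v+i\big(P_{aj}-\tfrac12\big),\quad M_a(v)=L_{a1}(v)\cdots L_{aN}(v),\quad t(v)={\rm tr}_aM_a(v). \tag{11}
$$
We recall the standard properties [12]. With $R_{ab}(v)=v+iP_{ab}$,
$$
R_{ab}(v-w)M_a(v)M_b(w)=M_b(w)M_a(v)R_{ab}(v-w), \tag{12}
$$
and the operators $t(v)$ commute. Up to signs and order, the entries $M^{\alpha\beta}(\bar v)$ are the adjoints of the entries of $M(v)$, and $t(\bar v)=t(v)^\dagger$. Moreover, $i^{-N}t(i/2)$ is the translation by one site, $M_a(i/2)=t(i/2)P_{a1}$, and $t(iy)^{-1}\partial_yt(iy)=H_N$ at $y=1/2$.

By the theorem of Yang and Yang [13], for even $N$ the ground state $\Omega$, which is a real singlet, is a Bethe vector with $N/2$ distinct real roots $\mu_j$. Thus $t(v)\Omega=\Lambda(v)\Omega$, where
$$
\Lambda(v)Q(v)=(v+\tfrac i2)^NQ(v-i)+(v-\tfrac i2)^NQ(v+i),\qquad Q(v)=\prod_j(v-\mu_j). \tag{13}
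$$
Let $S$ be the closed strip $|{\rm Im}\,v|\le1/2$. The proof has four steps.

(i) *Bounds uniform in $N$.* We start with a partial fraction expansion due to Pronko and Stroganov [14]. The function $\Xi(v)=v^N/[Q(v+\frac i2)Q(v-\frac i2)]$ has complex conjugate residues at $\mu_j\pm i/2$. By Eq. (13) at $v=\mu_j$, these residues are also opposite. Hence there is a function $f(v)=v+\sum_jr_j/(v-\mu_j)$, with real $r_j$, such that
$$
i\,\Xi(v)=f(v+\tfrac i2)-f(v-\tfrac i2),\qquad \frac{i\Lambda(v)}{Q(v+i)Q(v-i)}=f(v+i)-f(v-i). \tag{14}
$$
For real $x$, we have ${\rm Im}f(x+i/2)=\Xi(x)/2\ge0$. The minimum principle, applied to ${\rm Im}(f(v)-v)$, gives ${\rm Im}f(v)\ge{\rm Im}\,v-1/2$ whenever ${\rm Im}\,v\ge1/2$. The last expression in Eq. (14) therefore has imaginary part at least $1$ on $S$, so $\Lambda$ has no zeros there.

Both $f_1=f(x+i/2)$ and $f_3=f(x+3i/2)$ lie in the closed upper half-plane. Equation (14) then yields
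$$
\frac{|x+i|^N}{|\Lambda(x+i/2)|}=\left|\frac{f_3-f_1}{f_3-\bar f_1}\right|\le1 .
$$
Since $L(x+i/2)/|x+i|$ is unitary, the inequality
$$
\|M^{\alpha\beta}(v)\|\le|\Lambda(v)| \tag{15}
$$
holds on the upper edge of $S$. It holds on the lower edge by taking adjoints, and throughout $S$ by the maximum principle.

Next we use fusion [15]. Let $\Pi=(1-P_{00'})/2$ be the singlet projector of two auxiliary spins. For a site $s$, direct multiplication gives
$$
\begin{aligned}
\Pi\,L_{0s}(u-\tfrac i2)L_{0's}(u+\tfrac i2)&=(1+u^2)\,\Pi,\\
L_{0s}(u-\tfrac i2)L_{0's}(u+\tfrac i2)\,(1-\Pi)&=u\,(u+i\,\mathbf S\cdot\boldsymbol\sigma_s)(1-\Pi).
\end{aligned}
$$
Here $\mathbf S$ is the spin of the triplet, so $\mathbf S\cdot\boldsymbol\sigma_s$ has eigenvalues $1$ and $-2$. It follows that $u(u+i\,\mathbf S\cdot\boldsymbol\sigma_s)/(1+u^2)$ is unitary for ${\rm Im}\,u=1/2$. As before, the entries of its product over all sites have norm at most $1$ on $S$. They vanish to order $N$ at $u=0$. Since $\tanh(\pi u/2)$ maps the interior of $S$ onto the unit disk, the Schwarz lemma bounds them by $\tau^N$, where $\tau=|\tanh(\pi u/2)|$. Thus
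$$
F(u)=\frac{M_0(u-\frac i2)M_{0'}(u+\frac i2)}{(1+u^2)^N}\quad\text{satisfies}\quad \Pi F=\Pi,\quad F(1-\Pi)=O(\tau^N). \tag{16}
$$
Taking the auxiliary trace, we obtain, in operator norm and for either parity of $N$,
$$
t(u-\tfrac i2)\,t(u+\tfrac i2)=(1+u^2)^N\,[1+O(\tau^N)]. \tag{17}
$$

(ii) *The thermodynamic limit.* Consider the matrices, acting on auxiliary spins $0,\dots,m$,
$$
D^N(v_0,\dots,v_m)=\frac{\langle\Omega|M_0(v_0)\cdots M_m(v_m)|\Omega\rangle}{\Lambda(v_0)\cdots\Lambda(v_m)}. \tag{18}
$$
They are $SU(2)$ invariant and have unit trace. By Eq. (15), their entries are bounded by $1$ on $S^{m+1}$. When all arguments equal $i/2$, $D^N$ is the reduced density matrix of $m+1$ consecutive spins.

These matrices approximately obey the reduced quantum Knizhnik–Zamolodchikov equations [16–18]. The equations and the idea of a uniqueness argument are known [17,18]. We give the details because we need control of the limit on all of $S^{m+1}$.

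Put $\mathbf v=(v_1,\dots,v_m)$ and $\mathbb L(u)=L_{10}(v_1-u)\cdots L_{m0}(v_m-u)$. Write $\tilde X={\rm tr}_0X-X$. This involution preserves the trace and the Hilbert–Schmidt norm, and $\tilde{\mathbb L}=\tilde L_{m0}\cdots\tilde L_{10}$ with $\tilde L(w)=w+i/2-iP$. The equations are
$$
\check R\,D(\dots,v_j,v_{j+1},\dots)=D(\dots,v_{j+1},v_j,\dots)\,\check R,\qquad \check R=(v_j-v_{j+1})P_{j,j+1}+i, \tag{19}
$$
$$
\Pi_{01}D(u-\tfrac i2,u+\tfrac i2,v_2,\dots)=D(u+\tfrac i2,u-\tfrac i2,v_2,\dots)\,\Pi_{01}=\Pi_{01}\otimes D(v_2,\dots), \tag{20}
$$
$$
D(u-\tfrac i2,\mathbf v)=\tilde W(u)\,\tilde{\mathbb L}(u),\qquad W(u)=\mathbb L(u)^{-1}D(u+\tfrac i2,\mathbf v). \tag{21}
$$
For $D^N$, Eq. (19) is exact by Eq. (12). Equation (20) holds up to $O(\tau^N)$ by Eqs. (16), (17) and (19).

To obtain Eq. (21), let $Z=D^N(u-\frac i2,u+\frac i2,\mathbf v)$ act on the spins $0,0',1,\dots,m$. Equation (16) gives $Z=Z\Pi+O(\tau^N)$. Any matrix of the form $Z\Pi$ equals $2X_{0'}\Pi$ with $X={\rm tr}_0(Z\Pi)$. In our case, $X=D^N(u+\frac i2,\mathbf v)+O(\tau^N)$. Commuting $M_{0'}$ to the right by Eq. (12), we also have
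$$
D^N(u-\tfrac i2,\mathbf v)={\rm tr}_{0'}\big(\mathbb L_{0'}^{-1}Z\,\mathbb L_{0'}\big).
$$
The identities $\Pi\,\mathbb L_{0'}=\Pi\,\tilde{\mathbb L}_0$ and ${\rm tr}_{0'}(2W_{0'}\Pi)=\tilde W_0$ now give Eq. (21), with an error $O(\tau^N)$ once the denominator of $\mathbb L^{-1}$ is cleared.

To pass to the limit on the edges of $S$, confine all arguments to a bounded set within distance $\delta$ of $S$. For $|{\rm Im}\,u|\le\delta$, the entries of $M(u\pm i/2)$ have norm at most $\max(|u+i|,|u-i|)^N$. Together with Eq. (17), this shows that, for large $N$, Eq. (15) persists up to a factor $Ce^{CN\delta}$. For small $\delta$, the error in Eq. (21) is therefore still exponentially small.

Using Eqs. (19) and (21), we move each argument lying outside $S$ to the first position and shift it by $\pm i$ into $S$. This bounds $pD^N$ uniformly in $N$, for some fixed nonzero polynomial $p$. The maximum principle on small circles avoiding the zeros of $p$ then bounds $D^N$ locally. By Montel's theorem, every subsequence has a further subsequence that converges, for all $m$, locally uniformly in a neighborhood of $S^{m+1}$. The limits obey Eqs. (19)–(21) exactly.

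We claim that these equations have only one solution that is holomorphic near $S^{m+1}$, bounded on it, $SU(2)$ invariant and of unit trace for every $m$. With one argument, $D=1/2$. Proceed by induction, and let $X(w,\mathbf v)$ be the difference of two solutions with $m+1$ arguments. Fix distinct real $v_1,\dots,v_m$.

Equation (21) continues $X$ meromorphically to all $w$. On the line ${\rm Re}\,w=v_1$, a pole can be created only at $w=v_1-2i$ or $w=v_1+2i$. The respective residues contain the factors
$$
\Pi_{01}X(v_1-i,v_1,\dots)\quad\text{and}\quad X(v_1+i,v_1,\dots)\,\Pi_{01}.
$$
Both vanish by Eq. (20) and the induction hypothesis. Indeed, Eq. (21) continues them holomorphically in $v_1$, from ${\rm Im}\,v_1=\pm1/2$ to the real axis. By Eq. (19), the lines ${\rm Re}\,w=v_j$ are all free of poles, so $X$ is entire in $w$.

A shift of $w$ by $\pm i$ changes the Hilbert–Schmidt norm of $X$ by a factor $1+O(1/|w|)$. Hence $X$ grows at most polynomially. Being bounded on $\mathbb R$, it is independent of $w$. In particular, $\Pi_{01}X=0$ identically.

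Suppose that, for all arguments, the range of $X$ is symmetric in the spins $0,\dots,j-1$, where $j\ge2$. By Eq. (19), the same is true of $P_{j-1,j}X$. The range of $X$ is then symmetric in $0,\dots,j$, and by induction it is totally symmetric. By $SU(2)$ invariance, $X$ is a multiple of the symmetrizer. Since ${\rm tr}X=0$, we conclude that $X=0$.

Thus the whole sequence $D^N$ converges to a limit $D$, and Eq. (3) is well defined. A common real shift of all arguments preserves the class of solutions. Uniqueness therefore gives
$$
D(v_0+a,\dots,v_m+a)=D(v_0,\dots,v_m) \tag{22}
$$
for real $a$, and by analyticity whenever all the arguments lie in $S$.

(iii) *Insertion of a spin.* Let
$$
\kappa(v)=2\,\frac{\Gamma(\frac54+\frac{iv}2)\Gamma(\frac54-\frac{iv}2)}{\Gamma(\frac34+\frac{iv}2)\Gamma(\frac34-\frac{iv}2)},\qquad\text{so that}\quad\kappa(v+\tfrac i2)\,\kappa(v-\tfrac i2)=1+v^2. \tag{23}
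$$
This function is holomorphic and nonzero for $|{\rm Im}\,v|<3/2$ and positive on $\mathbb R$. It satisfies $\kappa(\pm i/2)=1$, and $\kappa(v)=\pm v+O(1)$ as ${\rm Re}\,v\to\pm\infty$.

Add one spin to the ring, and measure the commuting normal operators $t_{N+1}(v)/[\Lambda(v)\kappa(v)]$ in the state $\frac12\otimes|\Omega\rangle\langle\Omega|$. The outcome is a random function $T_N(v)$, real on $\mathbb R$. The proof of Eq. (15) shows that $|T_N|\le2$ on $S$.

Let $\mathcal K$ be the compact space of holomorphic functions in the interior of $S$ that have these two properties. The moments of $T_N$ converge by step (ii). Hence $T_N$ converges in law to a random element $T$ of $\mathcal K$, with
$$
\mathbb E\prod_{j=1}^mT(v_j)=\frac{{\rm tr}\,[\mathbb L(0)D(\mathbf v)]}{2\prod_j\kappa(v_j)}. \tag{24}
$$
Here spin $0$ is the added one, and $D(\mathbf v)$ acts on the spins $1,\dots,m$. By Eq. (22),
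$$
\mathbb E\,T(v)=\frac v{\kappa(v)},\qquad \mathbb E\,T(v)T(w)=\frac{vw+\gamma(v-w)}{\kappa(v)\kappa(w)}, \tag{25}
$$
where $\gamma$ is holomorphic near the strip $|{\rm Im}\,v|\le1$.

Equation (17) gives $|T_N(x+i/2)|\to1$. Since the moments converge near $S^m$, we have $\mathbb E(1-|T(x+iy)|^2)^2\to0$ as $y\uparrow1/2$. Almost surely, then, the boundary values of $T$ are unimodular almost everywhere.

Differentiating Eq. (25) gives $\mathbb E|T'(x+iy)|^2\le C/(1+x^2)$, uniformly in $|y|<1/2$. By Fatou's lemma and weak compactness, the boundary function almost surely has a derivative in $L^2(\mathbb R)$, whose squared norm has finite mean. In particular, $T$ is continuous on $S$ and extends across the edges by reflection.

In the variable $z=e^{\pi v}$, the inner function $T$ is therefore a Blaschke product times $e^{-bz-b'/z}$, with $b,b'\ge0$. On the edge, $|T'|$ is a sum of nonnegative contributions from these factors. Square integrability forces $b=b'=0$. A zero $a_j$ contributes
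$$
\frac{2\pi e^{\pi x}\,{\rm Re}\,a_j}{|ie^{\pi x}-a_j|^2}.
$$
If $\alpha_j\ge0$, this exceeds $c/\cos\alpha_j$ on an interval of length $c\cos\alpha_j$. The other zeros are complex conjugates of these. Hence $\mathbb E\sum_j1/\cos\alpha_j<\infty$, so there are finitely many zeros and $\mathbb E\Theta<\infty$. The first formula in Eq. (25) forces $T(\pm\infty)=\pm1$. This proves Eq. (5) with $\nu$ odd.

It remains to bound $\mathbb E\nu$. We have $\pi\nu=\int|T'(x+i/2)|\,dx$, and $|T'(x+i/2)|$ is the limit of $(1-|T(x+iy)|^2)/(1-2y)$ as $y\uparrow1/2$. Fatou's lemma and Eq. (25) give
$$
\mathbb E|T'(x+\tfrac i2)|\le\frac{c_0}{1+x^2}-\partial_y\log|\kappa(x+iy)|\Big|_{y=1/2},\qquad c_0=\frac12\,\partial_y\,\mathbb E|\kappa(iy)T(iy)|^2\Big|_{y=1/2}.
$$
The term with $\log|\kappa|$ integrates to zero, by the Cauchy–Riemann equations and because $\arg\kappa(x+i/2)\to0$ at both ends. Derivatives of moments converge as well, so $c_0$ is the limit of $\langle H_{N+1}\rangle-\langle H_N\rangle$. The insertion replaces one bond by two bonds of mean $1/2$. Therefore $\mathbb E\nu\le c_0=1-\omega(1)\le2$.

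(iv) *A contour integral.* Fix real $v_1,\dots,v_m$. Put $\Phi(T)=\prod_jT(v_j)$ and $T_x(v)=T(v-x)$. Define $W(u)$ by the second formula in Eq. (21) for $-1\le{\rm Im}\,u\le0$, and by the first for $0\le{\rm Im}\,u\le1$. The matrices $\mathbb L(u)$ and $\tilde{\mathbb L}(u)$ are invertible on these respective strips, with inverses of order $|u|^{-m}$ at infinity. The two definitions agree on the real axis. Hence
$$
h(u)={\rm tr}\,W(u)\prod_{j=1}^m\kappa(v_j-u) \tag{26}
$$
is bounded and holomorphic for $|{\rm Im}\,u|\le1$.

Equation (23) implies $\kappa(w+i)L(w+i)^{-1}=\tilde L(w)/\kappa(w)$ and $\kappa(w-i)\tilde L(w-i)^{-1}=L(w)/\kappa(w)$. Consequently,
$$
h(i)=\frac{{\rm tr}[\mathbb L(0)D(\frac i2,\mathbf v)]}{\prod_j\kappa(v_j)},\qquad h(-i)=\frac{{\rm tr}[\tilde{\mathbb L}(0)D(-\frac i2,\mathbf v)]}{\prod_j\kappa(v_j)}.
$$
Compare this with Eq. (24), which extends to $S$ by continuity, taken with an extra first argument $\pm i/2$. The extra factor $L$ equals $iP$ or $-i(1-P)$. The trace over the added spin then turns $\mathbb L$ into $i\mathbb L$ or $-i\tilde{\mathbb L}$. By Eq. (22), a real shift of $u$ amounts to the opposite shift of the $v_j$. Thus
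$$
h(x\pm i)=\mp2i\,\mathbb E\big[e^{\pm i\varphi}\Phi(T_x)\big],\qquad x\in\mathbb R. \tag{27}
$$
Cauchy's formula with the kernel $1/\sinh\frac\pi2(w-u)$ now gives
$$
h(u)=\int_{\mathbb R}\frac{h(x+i)+h(x-i)}{4\cosh\frac\pi2(x-u)}\,dx=\int_{\mathbb R}\frac{\mathbb E[\sin\varphi\;\Phi(T_x)]}{\cosh\frac\pi2(x-u)}\,dx .
$$
Finally, take all $v_j=0$ and $u=-i/2$. Then $\mathbb L(u)$ is $i^m$ times the cyclic permutation of the spins $0,\dots,m$. By Eq. (22), $D(0,\dots,0)$ is the physical density matrix. Hence $\omega(m)=i^mh(-i/2)$, and the substitution $x\to-x$ yields Eq. (6).

***Derivation of the second result.***—We first determine the behavior of $\eta$ at the endpoints, and then show that the amplitude is nonzero.

(i) *The endpoints.* The phase $e^{i\varphi}$ is the product of the unimodular numbers $(i-a_j)/(i+\bar a_j)$. Each lies within $4|a_j|$ of $1$ and within $4/|a_j|$ of $-a_j/\bar a_j$. By conjugation symmetry, the product of $-a_j/\bar a_j$ over $|a_j|>1$ is $\pm1$. Therefore
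$$
|\sin\varphi|\le4\sum_je^{-\pi|x_j|},\qquad |e^{i\varphi}-1|\le\min(2,2q\Theta)\le2\sqrt{q\Theta}. \tag{28}
$$
The second bound shows that the expectation defining $A$ converges absolutely.

For real $x$, the $j$th factor $B_j$ in Eq. (5) satisfies $1-|B_j(x)|^2\ge e^{-\pi|x-x_j|}\cos\alpha_j$. If $|T(x)|\ge1-\varepsilon$ with $\varepsilon\le1/2$, then $\sum_j(1-|B_j|^2)\le-\log|T(x)|^2\le4\varepsilon$. For such $x$, Eq. (28) gives $|\sin\varphi|\le16\,\varepsilon\Theta e^{\pi|x|}$. It follows that
$$
|\sin\varphi|\int\frac{\mathbf 1\{|T(x)|\ge1-\varepsilon\}}{|\cosh\frac\pi2(x-\frac i2)|}\,dx\le2\int\min\big(1,16\,\varepsilon\Theta e^{\pi|x|}\big)e^{-\pi|x|/2}dx\le C\sqrt{\varepsilon\Theta}.
$$

For fixed $T$, we have $T(x)=1-qe^{-\pi x}+O(e^{-2\pi x})$ as $x\to+\infty$. For small $\varepsilon$, the set $\{T\ge1-\varepsilon\}$ is thus a half-line $[x_\varepsilon,\infty)$ with $qe^{-\pi x_\varepsilon}\sim\varepsilon$. There the kernel in Eq. (6) is asymptotic to $2e^{i\pi/4}e^{-\pi x/2}$. Since $\mathbb E\Theta<\infty$, dominated convergence gives
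$$
|\eta|\big(|\lambda|\ge1-\varepsilon\big)\le C\sqrt\varepsilon,\qquad \eta([1-\varepsilon,1])=\frac{Ae^{i\pi/4}}{\sqrt\pi}\sqrt\varepsilon+o(\sqrt\varepsilon). \tag{29}
$$
Integrating by parts, we obtain, as $s\to\infty$,
$$
\int_0^1\lambda^s\,|\eta|(d\lambda)=O(s^{-1/2}),\qquad\int_0^1\lambda^s\,\eta(d\lambda)=\frac{Ae^{i\pi/4}}{2\sqrt s}+o(s^{-1/2}). \tag{30}
$$
All $\omega(m)$ are real, and a measure on $[-1,1]$ is determined by its moments. Hence $\eta(-B)=\overline{\eta(B)}$. Equations (6) and (30) now give the expansion in Eq. (7).

(ii) *Positivity of $A$.* Since $\nu$ is odd and $\mathbb E\nu\le2$, the event $\nu=1$ has probability at least $1/2$. On this event, $a_1>0$ and $\sin\varphi=2a_1/(1+a_1^2)>0$. It suffices to prove that the event $\nu\ge3$ makes a nonnegative contribution to $A$.

Applying Cauchy's theorem to $e^{-u^2}h(u)$ and using Eq. (27), we find
$$
\sum_\pm\int_{\mathbb R}e^{-(x\pm i)^2}\,\mathbb E\big[e^{\pm i\varphi}\Phi(T_x)\big]\,dx=0. \tag{31}
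$$
The left-hand side integrates $\Phi$ against a finite complex measure on $\mathcal K$. By the Stone–Weierstrass theorem, this measure vanishes. So Eq. (31) holds for every bounded Borel $\Phi$.

Choose $\Phi=\mathbf 1_{\nu\ge3}\,q^{-ik/2}$ with $k$ real. Then $\Phi(T_x)=e^{-i\pi kx/2}\Phi(T)$, and the Gaussian integration gives
$$
\sum_\pm\mathbb E\big[\mathbf 1_{\nu\ge3}\,e^{\pm i\varphi}(\pm i\xi)^{ik}\big]=0,\qquad \xi=\varepsilon q^{-1/2},
$$
for every $\varepsilon>0$. We integrate over $k$ using the Mellin formula
$$
\frac w{(1+w)^2}=\frac12\int_{\mathbb R}\frac{k\,w^{ik}}{\sinh\pi k}\,dk,\qquad|\arg w|<\pi .
$$
After division by $\varepsilon$, the result is
$$
\mathbb E\left[\mathbf 1_{\nu\ge3}\,\frac{\sin\varphi}{\sqrt q}\,\frac{1-\xi^2}{(1+\xi^2)^2}\right]=\mathbb E\left[\mathbf 1_{\nu\ge3}\,\frac{\cos\varphi}{\sqrt q}\,\frac{2\xi}{(1+\xi^2)^2}\right]. \tag{32}
$$
By Eq. (28), both $q^{-1/2}|\sin\varphi|$ and $q^{-1/2}\mathbf 1_{\cos\varphi<0}$ are at most $2\sqrt\Theta$. As $\varepsilon\to0$, the negative part of the integrand on the right therefore has vanishing expectation. The left-hand side tends to $\mathbb E[\mathbf 1_{\nu\ge3}\,q^{-1/2}\sin\varphi]$, which is thus nonnegative. This proves $A>0$.

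***Derivation of the third result.***—Substituting Eq. (6) into Eq. (4) performs the sum over $m$ exactly:
$$
G(r)=\frac12\int_{-1}^1g_r(i\lambda)\,\eta(d\lambda)={\rm Re}\int_0^1g_r(i\lambda)\,\eta(d\lambda). \tag{33}
$$
Here we used that $g_r$ has real coefficients and that $\eta$ has no atom at $0$.

By Wick's theorem, $(z-1)g_r(z)$ is the determinant of $\delta_{xy}+(z-1)K_{xy}$ with rows $x=r,1,\dots,r-1$ and columns $y=0,\dots,r-1$. Moving the first row to the bottom gives
$$
(1-z)\,g_r(z)=\mathcal D_r\Big[-e^{-i\theta}\big(1+(z-1)\mathbf 1_{|\theta|<\pi\rho}\big)\Big], \tag{34}
$$
where $\mathcal D_r[\,\cdot\,]$ is the $r\times r$ Toeplitz determinant with the indicated symbol on $-\pi<\theta\le\pi$.

We need the following case of the Fisher–Hartwig formula, proved by Ehrhardt [19] (see also Theorem 1.1 of Ref. [20] and the remarks after it). Let $\phi_j$ be the $2\pi$-periodic function equal to $e^{i\beta_j(\theta-\theta_j-\pi)}$ on $(\theta_j,\theta_j+2\pi)$, and let $e^{i\theta_1}\ne e^{i\theta_2}$. Then
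$$
\mathcal D_r[\phi_1\phi_2]\sim r^{-\beta_1^2-\beta_2^2}\,\big|e^{i\theta_1}-e^{i\theta_2}\big|^{2\beta_1\beta_2}\prod_{j=1}^2\mathcal G(1+\beta_j)\,\mathcal G(1-\beta_j). \tag{35}
$$
This holds uniformly on compact sets of parameters on which $|{\rm Re}(\beta_1-\beta_2)|<1$ and neither $\beta_j$ is a nonzero integer.

For $0<\lambda\le1$, write $z=i\lambda=e^{2\pi ib}$ with $b=\frac14+\frac{\log\lambda}{2\pi i}$. The symbol in Eq. (34) equals $e^{i\pi\rho(2b-1)}\phi_1\phi_2$, where
$$
\theta_1=-\pi\rho,\quad\theta_2=\pi\rho,\qquad\beta_1=-b,\quad\beta_2=b-1 .
$$
Since ${\rm Re}(\beta_1-\beta_2)=1/2$, Eq. (35) applies. For $1-\lambda\le r^{-1/2}$, we have $b=\frac14+O(r^{-1/2})$. Uniformly in this range,
$$
g_r(i\lambda)=\frac{E\,e^{i\pi/4}}{\sqrt2}\,\frac{e^{-ik_Fr}\lambda^{\rho r}}{r^{5/8}}\,[1+o(1)],\qquad E=\mathcal G(\tfrac14)\mathcal G(\tfrac34)\mathcal G(\tfrac54)\mathcal G(\tfrac74)\,(2\sin\pi\rho)^{3/8}. \tag{36}
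$$

The remaining values of $\lambda$ contribute $O(e^{-c\sqrt r})$ to Eq. (33). Indeed, with $K$ restricted to the sites $1,\dots,r-1$, the Cauchy–Schwarz inequality gives
$$
|g_r(i\lambda)|^2\le\langle\lambda^{2\mathcal N_r}\rangle=\det\big[1-(1-\lambda^2)K\big]\le e^{-(1-\lambda^2)\rho(r-1)}.
$$
We insert Eq. (36) into Eq. (33) and apply Eq. (30) with $s=\rho r$. The bound on $|\eta|$ controls the error term. We arrive at
$$
G(r)=\frac{AE}{2\sqrt{2\rho}}\,\frac{{\rm Re}\,(ie^{-ik_Fr})}{r^{9/8}}+o(r^{-9/8}),
$$
which proves Eqs. (8) and (10).

The series $n(k)=\rho/2+2\sum_{r\ge1}G(r)\cos kr$ thus converges absolutely, and $n$ is continuous. The remainder in Eq. (8) contributes at most
$$
\sum_{r\ge1}o(r^{-9/8})\min(2,\,r|k-k_F|)=o(|k-k_F|^{1/8})
$$
to $n(k)-n(k_F)$. The leading term contributes $C_\rho[J(k+k_F)-J(k-k_F)]$ to $n(k)$, where $J(p)=\sum_{r\ge1}r^{-9/8}\sin pr$. This is the imaginary part of a polylogarithm. It is smooth near $2k_F\in(0,\pi)$, while
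$$
J(p)=8\,\Gamma(\tfrac78)\sin(\tfrac\pi{16})\,{\rm sgn}(p)\,|p|^{1/8}+O(p),\qquad p\to0 .
$$
Equation (9) follows.
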